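# Local cohomology of regular local rings has closed support

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ma recently showed that a local cohomology module of a ramified regular local ring can have infinitely many associated primes. We prove that it always has finitely many minimal primes. Thus local cohomology has closed support over every regular local ring, and the same holds over every regular ring of finite type over $\mathbb Z$. Over a complete regular local ring with algebraically closed residue field, we show that the finiteness conjectures of Huneke and Lyubeznik hold up to bounded $p$-power torsion. We also prove depth-three vanishing in the ramified case, answering a question of Ma. The main new tool is a construction of divisible local cohomology classes from $p$-adic Hodge theory.

## 1. Introduction

Huneke [Hu] and Lyubeznik [L1] asked whether the modules $H^i_I(R)$ over a regular ring have finitely many associated primes and finite Bass numbers. For regular local rings the answer is yes in characteristic $p$ [HS], in equal characteristic zero [L1], and in unramified mixed characteristic [L3]. The set of associated primes is also finite for smooth $\mathbb Z$-algebras [BBLSZ]. Ma [M1] showed that both properties fail for ramified regular local rings.

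A weaker question, also attributed to Huneke and Lyubeznik, is whether $H^i_I(R)$ has finitely many *minimal* primes, that is, closed support. This is known for local rings of dimension at most four and for ideals of cohomological dimension at most two [HKM], and for hypersurfaces in characteristic $p$ [KZ, HNB]. Bhatt and Ma [BM] showed that it fails for normal local domains. These results leave open the case of ramified regular rings, which we settle.

**Theorem A.** *Let $R$ be a regular ring that is local or finitely generated over $\mathbb Z$. Then $\operatorname{Supp}H^i_I(R)$ is Zariski closed for every ideal $I$ and every $i$.*

Ma's counterexamples are killed by $p$. The next theorem shows that bounded torsion is the only source of such examples.

**Theorem B.** *Let $R$ be a complete regular local ring of mixed characteristic $(0,p)$ with algebraically closed residue field. For all $I$ and $i$ there is an $R$-linear map $H^i_I(R)\to H'$, with kernel and cokernel killed by a power of $p$, such that $H'$ has finitely many associated primes and finite Bass numbers.*

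**Theorem C.** *Let $R$ be a regular local ring of mixed characteristic and dimension $d$, and let $t=\operatorname{depth}R/I$. Then $H^i_I(R)$ is a $\mathbb Q$-vector space for $i>d-t$. Moreover:*

1. *If $t\ge3$, then $\operatorname{cd}(I)\le d-3$.*
2. *If $t\ge4$ and $R$ is essentially of finite type over a DVR, then $\operatorname{cd}(I)\le d-4$.*

Ma [M2] proved Theorem C for unramified $R$ and asked whether (1) holds in the ramified case. In that case the analogue for depth two follows from Scheffelin's second vanishing theorem [Sc].

Throughout, $k$ is an algebraically closed field of characteristic $p$, $W=W(k)$, and $K=W[1/p]$. We write $N[a]$ for the kernel of $a$ on a module $N$, and call $N$ *$a$-divisible* if $aN=N$. All three theorems follow from the next one.

**Theorem D.** *Let $(A,\mathfrak m)=W[[x_1,\dots,x_n]]$, let $g\in p+\mathfrak m^2$ with $g\notin pA$, and let $I\ni g$ be an ideal. Put $M=H^i_I(A)$.*

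*(a) For every $r$, the submodule $M/p^rM\subseteq H^i_I(A/p^r)$ equals its Frobenius pullback.*

*(b) For some $N$, the module $M$ has a $g$-divisible submodule containing $p^NM$.*

If $A/g$ were formally smooth over $W$, Kashiwara's equivalence would give $M=gM$. In the ramified case no derivation is transverse to $g$. As a substitute, we use that a perfectoid cover of $V(I)$ deforms in the direction of $g$, by Fontaine's functor $A_{\inf}$. For polynomial data, Section 3 uses this deformation to construct divisible classes that generate $M[1/p]$. Section 4 controls the remaining torsion using Frobenius, Section 5 passes to power series, and Section 6 deduces Theorems A–C.

## 2. Unit modules

A *chart* is a ring $A$ of one of two kinds:

- the $p$-adic completion of $W[x][1/h]$, where $x=x_1,\dots,x_n$;
- the completion of $W[x]$ at a maximal ideal containing $p$ (a *local chart*).

Let $\varphi$ be the Frobenius lift with $\varphi(x_a)=x_a^p$, and put $\delta(g)=(\varphi(g)-g^p)/p$. The ring $A$ is finite free over $\varphi(A)$.

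Let $D$ be the ring generated by $A$ and the divided derivatives $\partial^{[\alpha]}$. If $\partial\in D$ has order less than $r$, then
$$\partial a^r\in aD\qquad(a\in A).\tag{2.1}$$
Hence, for a multiplicative set $\Sigma$, the largest $\Sigma$-divisible $A$-submodule of a $D$-module is a $D$-submodule. Extensions of divisible modules are divisible, so the quotient has no nonzero $\Sigma$-divisible submodule.

**Lemma 2.1.** *Every subquotient of the $D_{W[x]}$-module $H^i_J(W[x][1/h])$ that is killed by $p$ has finite length.*

*Proof.* By the Čech complex, it is a subquotient of a finite sum of copies of some $W[x][1/f]$. Filter the latter by
$$F_l=\{a/f^l:\deg a\le l(1+\deg f)\}.$$
Then $F_l$ is $W$-free of rank $O(l^n)$, and $x^\alpha\partial^{[\beta]}F_l\subseteq F_{l+|\alpha|+|\beta|}$. The subquotient inherits a filtration by $k$-spaces of dimension $O(l^n)$. It has finite length by the theorem of Bavula and Lyubeznik [L4, Theorem 3.5]. ∎

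A *unit module* is a $p$-power torsion $A$-module $U$ with an isomorphism $\theta:U\to\varphi^*U$. We use $\theta$ to identify $U$ with every $\varphi^{e*}U$. Examples are $H^i_J(A/p^r)$ and $H^i_{J+(p)}(A)$. Since
$$D/p^r=\bigcup_e\operatorname{End}_{\varphi^e(A)}(A/p^r),$$
a unit module has a unique $D$-module structure for which $\theta$ is $D$-linear. Call $U$ *finite* if it is finitely generated over $D$.

For a submodule $L\subseteq U$, let $\Psi L$ be the smallest submodule with $L\subseteq\varphi^*\Psi L$. It is spanned by the coordinates of elements of $L$ in a basis of $A$ over $\varphi(A)$. Thus $\Psi$ preserves finite generation, and
$$\Psi(\varphi(a)L)=a\Psi L,\qquad DL=\bigcup_e\varphi^{e*}\Psi^eL,$$
where the union is increasing (compare [ABL]).

**Lemma 2.2.** *A finite unit module $U$ has a finitely generated $A$-submodule $L$ with $\Psi L=L$ and $U=DL=\bigcup_e\varphi^{e*}L$.*

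*Proof.* Write $U=DL_0$ with $L_0$ finitely generated. Then $\varphi^*(D\Psi L_0)=DL_0=U$, so $D\Psi L_0=U$ as well. For large $e$ we therefore have
$$\Psi L_0\subseteq\varphi^{e*}\Psi^eL_0,\qquad L_0\subseteq\varphi^{e*}\Psi^{e+1}L_0.$$
Applying $\Psi^e$ shows that $L=\Psi^eL_0$ works. ∎

Consequently, finite unit modules killed by $p$ are Lyubeznik's $F$-finite $F$-modules over $A/p$. By [L2], these have finite length over $D$ and finite Bass numbers, are preserved by pullback, and include $H^i_J(A/p)$. It follows that every finite unit module has finite length over $D$.

The next lemma is the argument of [KZ] and [HNB].

**Lemma 2.3.** *If $U$ is a finite unit module and $a\in A$, then $U/aU$ has closed support.*

*Proof.* Take $L$ as in Lemma 2.2. Suppose $L_{\mathfrak p}\subseteq aU_{\mathfrak p}$ at a prime $\mathfrak p\ni p$. Then $(\varphi^{e*}L)_{\mathfrak p}\subseteq\varphi^e(a)U_{\mathfrak p}\subseteq(a,p)U_{\mathfrak p}$ for all $e$. As $p$ is nilpotent on $U$, this gives $U_{\mathfrak p}=aU_{\mathfrak p}$. So $U/aU$ has the same support as the image of $L$ in it. ∎

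The following is a form of Dwork's trick of improving an estimate by Frobenius.

**Lemma 2.4.** *Suppose $\delta(g)\in A^\times$. Let $U$ be a unit module that is $g$-power torsion and is a union of finite unit submodules. If $U$ is $p$-divisible, then it is $g$-divisible.*

*Proof.* Let $u\in U$. Apply Lemma 2.2 to a finite unit submodule containing $u$, obtaining $L$. Choose $r$ such that $\theta^{-1}(1\otimes u)$ is a sum of operators of order less than $r$ applied to elements of $L$.

Choose a finitely generated $L'\subseteq U$ with $p^rL'=L$. For large $e$ we have $g^{p^e}L'=0$, so $\varphi^e(g)L'\subseteq pL'$. Then $L''=\Psi^eL'$ satisfies
$$gL''\subseteq pL'',\qquad p^rL''=L.$$
Since $\varphi(g)=g^p+p\delta(g)$, we get
$$\varphi(g)L''\subseteq pL''\subseteq\varphi(g)L''+p^2L''.$$
As $p$ is nilpotent on $L''$, it follows that $\varphi(g)L''=pL''$. Hence $L=\varphi(g)^rL''$.

By (2.1), $\theta^{-1}(1\otimes u)\in\varphi(g)U$. Thus $1\otimes u=0$ in $\varphi^*(U/gU)$, and faithful flatness gives $u\in gU$. ∎

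**Pullback.** We recall the standard crystalline functoriality of unit modules (compare [EK]). Let $\rho_1,\rho_2:B\to A$ be local maps of local charts that agree on $W$ and are congruent modulo $p$. For a $D_B$-module $U$ killed by a power of $p$, Taylor's formula
$$1\otimes u\longmapsto\sum_\alpha(\rho_1(x)-\rho_2(x))^\alpha\otimes\partial^{[\alpha]}u$$
gives a transitive and functorial isomorphism $\rho_1^*U\cong\rho_2^*U$.

Apply this to $\varphi\rho$ and $\rho\varphi$. We find that every local $W$-algebra map $\rho:B\to A$ induces a pullback functor on unit modules, even if $\rho$ does not commute with $\varphi$. These functors are compatible with composition. They preserve finiteness, because they are right exact and do so modulo $p$. The map $\rho^*H^i_J(B/p^r)\to H^i_{JA}(A/p^r)$ is a morphism of unit modules, by Taylor's formula on the Čech complex.

## 3. Divisible classes

Let $0\ne g\in I\subseteq W[x]$, and let $\mathbb T=\mathbb G_m^n$. Say that $I$ is *in general position* if no simple $D$-module constituent of any $H^b_I(\overline K[x^{\pm1}])$ has support stable under a positive-dimensional subtorus of $\mathbb T$.

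**Lemma 3.1.** *Given a closed point of $\mathbb A^n_k$, there is an affine change of coordinates over $W$ after which the point lies in $\mathbb T$ and $I$ is in general position.*

*Proof.* The constituents on $\mathbb A^n_{\overline K}$ have finitely many supports $V$, all contained in $V(g)$. Fix $V$ and $0\neq w\in\mathbb Z^n$. The affine coordinate systems in which $\sum w_ax_a\partial_a$ is tangent to $V$ form a Zariski closed set. This set is proper, because the affine group is transitive on nonzero tangent vectors. By Baire's theorem, countably many such sets cannot cover a nonempty $p$-adically open subset of $\operatorname{Aff}_n(W)$. ∎

**Setting for Sections 3 and 4.** Assume that $I$ is in general position. Let $A$ be the $p$-adic completion of $W[x][1/h]$, where $h=x_1\cdots x_n\delta(g)$. Let $\Sigma$ be the multiplicative set generated by the $\varphi^a(g)$ for $a\ge0$.

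By induction, $\varphi^a(g)$ is $p$ times a unit modulo $g$ for $a\geq1$. Hence
$$p\in(\varphi^a(g),\varphi^b(g))\qquad(a\ne b).\tag{3.1}$$
The closed sets $Y_a=V(\varphi^a(I))\subseteq\operatorname{Spec}A$ therefore have the same special fibre and pairwise disjoint generic fibres. Fix $i$ and put
$$M=H^i_I(A),\qquad N_a=(\varphi^{a*}M)[1/p],\qquad \mathbb M=\varinjlim_tH^i_{Y_0\cup\dots\cup Y_t}(A).$$
Then $\mathbb M[1/p]=\bigoplus_{a\ge0}N_a$. Let $G\subseteq\mathbb M$ be the largest $\Sigma$-divisible submodule.

**Proposition 3.2.** *The module $\mathbb M/G$ is $p$-power torsion.*

Let $C$ be the completion of $\overline K$. Put $A_{\inf}=W(\mathcal O_C^\flat)$, and let $\xi$ generate the kernel of $A_{\inf}\to\mathcal O_C$. We use three known theorems.

**(H1) Generic vanishing** ([GL]; over $\mathbb C$, [LMW1, Theorem 4.3] and [LMW2, Theorem 5.5]). Let $L$ be a simple regular holonomic $D$-module on $\mathbb T$ in characteristic zero. If the monodromy of $x^\mu$ avoids a certain proper Zariski closed set of characters, then $H^a_{\rm dR}(\mathbb T,Lx^\mu)=0$ for $a\ne n$. If in addition the support of $L$ is not stable under a positive-dimensional subtorus, then $H^n_{\rm dR}(\mathbb T,Lx^\mu)\ne0$. The references state this for perverse sheaves. We apply it through the Riemann–Hilbert correspondence and the Lefschetz principle.

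**(H2) Primitive comparison** [S2, Theorem 3.17]. For a proper rigid space $Z$ over $C$, the map $H^j(Z,\mathbb F_p)\otimes\mathcal O_C/p\to H^j(Z,\mathcal O^+/p)$ is an almost isomorphism.

**(H3) De Rham comparison** ([S1] in the smooth case; [Gu, Theorem 1.2.7 and Corollary 1.2.13] in general). Let $Z$ be a proper $K$-scheme, and let $H^j_{\rm dR}(Z)$ be its infinitesimal cohomology, which is the de Rham cohomology of [Ha]. Evaluation on the nilpotent thickenings $\mathbb B^+_{\rm dR}(S)/\xi^l\to S$ of affinoid perfectoids over $Z_C$ gives a natural map
$$\operatorname{comp}:H^j_{\rm dR}(Z)\to H^j(Z_C,\mathbb B^+_{\rm dR})=H^j(Z_C,\mathbb Q_p)\otimes B^+_{\rm dR}.$$
Its $B_{\rm dR}$-linear extension is an isomorphism. In particular it is injective.

*Proof of Proposition 3.2.* Put $j=n-i$.

**Step 1: a perfectoid cover and its deformation.** Let $P=(\mathbb P^1_W)^n$. Let $P_e\to P$ be the finite cover by $(\mathbb P^1_W)^n$ with coordinates $x_a^{1/p^e}$. Extend $I$ to a coherent ideal sheaf $\mathcal I$ on $P$, and let $Z_e\subseteq P_{e,K}$ be the subscheme it defines.

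There is a perfectoid space $\mathcal Y\sim\varprojlim_eZ_{e,C}$. It is the Zariski closed subspace defined by $\mathcal I$ in the perfectoid space $\varprojlim_eP_{e,C}$; see [S3, §II.2]. If $X$ is a principal open subset of a standard affine open of $P_k$, the part $\mathcal Y_X$ specializing to $X$ is affinoid perfectoid. Put
$$\Lambda(X)=W\big(\mathcal O^+(\mathcal Y_X)^\flat\big).$$
Sending $x_a^{1/p^e}$ to $[x_a^\flat]^{1/p^e}$ makes $\Lambda$ an $\mathcal O_{P_e}$-algebra, compatibly with $e$ and with Frobenius. This lifts the usual structure on $\Lambda/\xi=\mathcal O^+$. In particular, $\varphi^a(\mathcal I)$ maps into $\varphi^a(\xi)\Lambda$.

Let $\Xi$ be the multiplicative set generated by the $\varphi^a(\xi)$ for $a\ge0$. For $\sigma\in\Xi$, the sheaf $\Lambda_{r,\sigma}=\Lambda/(p^r,\sigma)$ is flat over $W/p^r$. It is quasi-coherent on $P$, since it is a finite iterated extension of copies of $\mathcal O^+/p$, which commutes with localization in $X$.

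Write $\Lambda_A=\Lambda(\operatorname{Spec}A/p)$. The map $A\to\Lambda_A$ commutes with $\varphi$ and sends $g$ to a multiple of $\xi$. Since $\delta(g)$ is a unit, [BS2, Lemma 2.24] shows that it is a unit multiple. Hence
$$\varphi^a(g)\Lambda_A=\varphi^a(\xi)\Lambda_A\qquad(a\ge0).\tag{3.2}$$

**Step 2: construction of elements of $G$.** Consider the maps
$$H^j(P,\Lambda_{r,\sigma})\xrightarrow{\ u\ }H^j(\mathcal Y_v,\mathbb A_{\inf}/(p^r,\sigma))\xleftarrow{\ b\ }H^j(\mathcal Y,\mathbb Z/p^r)\otimes_{\mathbb Z_p}A_{\inf}/\sigma,$$
where the middle term is $v$-cohomology. The map $b$ is an almost isomorphism. For $r=1$ and $\sigma=\xi$, this is the colimit of (H2) over the tower, as in the proof of [S3, Theorem IV.2.1]. The general case follows by dévissage.

Let $\varpi\ne0$ lie in the maximal ideal of $\mathcal O_C^\flat$. For $y\in H^j(P,\Lambda_{r,\sigma})$, choose $z$ with $b(z)=[\varpi]u(y)$, and put $\beta(y)=[\varpi]z$. The map $\beta$ is well defined, $A_{\inf}$-linear, and natural in $r$ and $\sigma$.

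Now take
$$\gamma\in\mathbf H:=\varprojlim_eH_j(Z_{e,C},\mathbb Z_p),\qquad\lambda\in\operatorname{Hom}_W(A_{\inf}/\sigma,W).$$
We obtain functionals $(\gamma\otimes\lambda)\beta:H^j(P,\Lambda_{r,\sigma})\to W/p^r$. Since $W/p^r$ is self-injective, Grothendieck duality for quasi-coherent sheaves turns them into a compatible family
$$m(\gamma,\lambda)\in\varprojlim_r\operatorname{Ext}^i_{P\otimes W/p^r}(\Lambda_{r,\sigma},\omega_P/p^r).$$
Restrict to $\operatorname{Spec}A/p^r$ and trivialize $\omega_P$ by $d\log x=\bigwedge_a dx_a/x_a$. For fixed $\gamma$ and $\varpi$, this gives an $A_{\inf}$-linear map
$$\varinjlim_\sigma\operatorname{Hom}_W(A_{\inf}/\sigma,W)\longrightarrow E:=\varinjlim_\sigma\varprojlim_r\operatorname{Ext}^i_{A/p^r}(\Lambda_A/(p^r,\sigma),A/p^r).\tag{3.3}$$

The source is $\Xi$-divisible. Indeed, multiplication by $\tau$ from $A_{\inf}/\sigma$ to $A_{\inf}/\sigma\tau$ is an injection of $p$-complete $W$-modules with torsion-free $p$-complete cokernel, so it splits over $W$. By (3.2), the $\Lambda_A$-span $E'$ of the image of (3.3) is $\Sigma$-divisible.

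For $\sigma=\prod\varphi^a(\xi)^{l_a}$, put $J_\sigma=\prod\varphi^a(I)^{l_a}A$. We have a map $A/J_\sigma\to\Lambda_A/\sigma$, and
$$\varprojlim_r\operatorname{Ext}^i_A(A/J_\sigma,A/p^r)=\operatorname{Ext}^i_A(A/J_\sigma,A).$$
These give an $A$-linear map $E\to\varinjlim_\sigma\operatorname{Ext}^i_A(A/J_\sigma,A)=\mathbb M$. **The image of $E'$ lies in $G$.**

**Step 3: reduction to a generation statement.** Take $\sigma=\xi^l$. Restrict $m(\gamma,\lambda)$ along $\mathcal O_{P_e}/\mathcal I^l\to\Lambda/\xi^l$ and use duality for $P_e\to P$. This gives
$$m_e\in\operatorname{Ext}^i_{P_e}(\mathcal O_{P_e}/\mathcal I^l,\omega_{P_e}).$$

Put $H=H^i_I(K[x^{\pm1}])$. Over $\mathbb T$, the sheaf $\mathcal O_{P_e}$ has basis $x^\mu$, where $\mu$ runs through representatives of $(p^{-e}\mathbb Z/\mathbb Z)^n$. Up to a nonzero constant, the local cohomology class of $m_e$ on the torus $\mathbb T_e\subseteq P_{e,K}$ is therefore
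$$\sum_\mu m_\mu x^{-\mu}\,d\log x.\tag{3.4}$$
Here $m_\mu\in H$ is obtained by restricting $m(\gamma,\lambda)$ along $1\mapsto[x^\flat]^\mu$. Since $E'$ is a $\Lambda_A$-module, each $m_\mu$ maps into $G[1/p]$.

Let $H^\circ\subseteq H$ be the $D$-submodule generated by all the $m_\mu$, for all choices. We shall prove that
$$H^\circ=H.\tag{3.5}$$
Since $G$ is a $D$-submodule, this gives $N_0\subseteq G[1/p]$.

The same statement also handles $N_a$. The automorphism $\varphi^{-a}$ of $\Lambda$ carries its $\mathcal O_P$-structure to its $\mathcal O_{P_a}$-structure, $\varphi^a(\mathcal I)$ to $\mathcal I\mathcal O_{P_a}$, and $\varphi^a(\xi)$ to $\xi$. It identifies the functionals of Step 2 for $\varphi^a(\xi)^l$ with those for $\xi^l$, semilinearly over $W$, changing only $\lambda$ and $\varpi$. General position is preserved by the isogeny $\mathbb T_a\to\mathbb T$. So (3.5), with $P_a$ in place of $P$, gives $N_a\subseteq G[1/p]$. It remains to prove (3.5).

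**Step 4: periods.** By [Ha, Chapter II, §5], the finite-dimensional space $H^{n+i}_{Z_e}(P_{e,K},\Omega^\bullet)$ is dual to $H^j_{\rm dR}(Z_e)$. The class $m_e$ defines an element of the first space. Up to sign, its pairing with $c\in H^j_{\rm dR}(Z_e)$ is its Serre pairing with the image $c_l\in H^j(P_{e,K},\mathcal O/\mathcal I^l)$ of $c$.

The map $\mathcal O_{P_e}/\mathcal I^l\to(\Lambda/\xi^l)[1/p]$ is a map of nilpotent thickenings over $Z_e$. By the definition of $\operatorname{comp}$, the image of $c_l$ in $H^j(\mathcal Y_v,\mathbb A_{\inf}/\xi^l)[1/p]$ is therefore the pullback of $\operatorname{comp}(c)$. Clear denominators and reduce modulo each $p^r$. Since $u(y)=b(z)$ implies $\beta(y)=[\varpi]^2z$, we obtain
$$\langle m_e,c\rangle=\pm\lambda\big([\varpi]^2\langle\gamma,\operatorname{comp}(c)\rangle\bmod\xi^l\big).\tag{3.6}$$

**Step 5: a generic character.** The group $\Gamma=\mathbb Z_p(1)^n$ acts on $Z_{e,C}$ through $\Gamma_e=\mu_{p^e}^n$. For a character $\chi$ of $\Gamma_e$, let $\varepsilon_\chi\in\mathbb Q_p[\Gamma_e]$ be the idempotent of its Galois orbit. It is Galois invariant, so it also acts on de Rham cohomology over $K$.

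We claim that there is a nonzero $s\in\mathbb Z_p[[\Gamma]]$ such that
$$\mathbf H[1/p]\to\varepsilon_\chi H_j(Z_{e,C},\mathbb Q_p)\quad\text{is surjective whenever }\chi(s)\ne0.\tag{3.7}$$
By the Lefschetz principle we may compute with complex points. Choose a finite triangulation of $Z_0(\mathbb C)$ compatible with the toric strata, and lift its open simplices to each $Z_e(\mathbb C)$. The inverse limit $\mathcal C$ of the cellular chain complexes is a bounded complex of finitely generated $\mathbb Z_p[[\Gamma]]$-modules. We have $H_j(\mathcal C)=\mathbf H$, and the termwise tensor product $\mathcal C\otimes\mathbb Z_p[\Gamma_e]$ is the chain complex of $Z_e(\mathbb C)$. Choose $s$ so that the terms and the homology of $\mathcal C[1/s]$ are free. Homology then commutes with specialization at $\chi$ when $\chi(s)\neq 0$. This proves (3.7).

By Weierstrass preparation, a nonzero power series with bounded coefficients in a finite extension of $\mathbb Q_p$ cannot vanish at all finite-order characters of $\Gamma$. So we can choose $e$ and a character $\chi$ of $\Gamma_e$ such that:

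- $\chi(s)\ne0$;
- $\chi$ is nontrivial on each of the $n$ factors;
- the conclusions of (H1) hold for every constituent of every $H^b_I(\overline K[x^{\pm1}])$, twisted by a monomial $x^{-\mu}$ of character $\chi$.

**Step 6: proof of (3.5).** Let $0\ne c\in\varepsilon_\chi H^j_{\rm dR}(Z_e)$. By (H3) and (3.7), some $\langle\gamma,\operatorname{comp}(c)\rangle\in B^+_{\rm dR}$ is nonzero. Since $[\varpi]$ is a unit in $B^+_{\rm dR}$, the value (3.6) is nonzero for suitable $l$ and $\lambda$. Thus the classes $\varepsilon_\chi m_e$ span $\varepsilon_\chi H^{n+i}_{Z_e}(P_{e,K},\Omega^\bullet)$.

Extend scalars to $\overline K$ and take $\chi$-components. Each toric boundary stratum of $Z_e$ is fixed pointwise by a factor of $\Gamma_e$, so the homology of the boundary has no $\chi$-component. Hence
$$H^{n+i}_{Z_e}(P_{e,\overline K},\Omega^\bullet)^\chi\cong H^{n+i}_{Z_e\cap\mathbb T_e}(\mathbb T_{e,\overline K},\Omega^\bullet)^\chi\cong H^n_{\rm dR}(\mathbb T,H_{\overline K}\,x^{-\mu}).$$
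The second isomorphism comes from the spectral sequence with terms $H^a_{\rm dR}(\mathbb T,H^b_I(\overline K[x^{\pm1}])x^{-\mu})$, which is concentrated in $a=n$ by (H1).

By (3.4), the classes of the $m_\mu x^{-\mu}d\log x$ span the last group. As $H^n_{\rm dR}$ is right exact,
$$H^n_{\rm dR}(\mathbb T,(H/H^\circ)_{\overline K}\,x^{-\mu})=0.$$
If $H\ne H^\circ$, a simple quotient of $(H/H^\circ)_{\overline K}$ would contradict the nonvanishing in (H1), because $I$ is in general position. This proves (3.5) and the proposition. ∎

## 4. Theorem D for polynomial data

**Proposition 4.1.** *In the setting of Section 3, statements (a) and (b) of Theorem D hold for $M=H^i_I(A)$.*

*Proof.* For a nonempty set $S\subseteq\mathbb N$, let $M_S$ be the colimit of the $i$-th local cohomology of $A$ along finite unions of the $Y_a$ with $a\in S$. Thus
$$M_{\{0\}}=M,\qquad M_{\{1\}}=\varphi^*M,\qquad M_{\mathbb N}=\mathbb M,\qquad M_{\{1,2,\dots\}}=\varphi^*\mathbb M.$$
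Put $Z=V(I,p)$, and let $T^i$ be the image of $H^i_I(A)[1/p]\to H^{i+1}_Z(A)$. Localization at $p$ gives an exact sequence
$$0\to H^i_Z(A)\Big/\sum_{a\in S}\varphi^{a*}T^{i-1}\to M_S\to\bigoplus_{a\in S}N_a\to\sum_{a\in S}\varphi^{a*}T^i\to0.\tag{4.1}$$
By (3.1), $\varphi^b(g)$ acts bijectively on $N_a$ for $a\ne b$. Every element of $\Sigma$ is congruent modulo $p$ to a power of $g$, which gives the following observation.

(∗) *If some $\varphi^b(g)$ acts bijectively on a $\Sigma$-torsion module, then so does $p$.*

**Step 1: Frobenius stability.** The kernel $G_{01}$ of $G\to\bigoplus_{a\ge2}N_a$ is $\varphi(g)$-divisible, since $\varphi(g)$ is injective on the target. By (∗), the image of $G_{01}$ in $N_0$ is a $\mathbb Q$-vector space. Its cokernel is torsion by Proposition 3.2. Hence $G_{01}\to N_0$ is surjective.

By (4.1), it follows that $T^i\subseteq\varphi^*T^i$. The $D$-submodules $\varphi^{a*}T^i[p]$ of $H^{i+1}_Z(A)[p]$ thus form an increasing chain, which stabilizes by Lemma 2.1. Faithful flatness gives $T^i[p]=\varphi^*T^i[p]$. Since $T^i$ is $p$-divisible and $\varphi^*T^i$ is $p$-power torsion, we conclude that $T^i=\varphi^*T^i$.

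This holds for every $i$, so the outer terms of (4.1) do not depend on $S$. For $S\subseteq S'$ we obtain exact sequences
$$0\to M_S\to M_{S'}\to\bigoplus_{a\in S'\setminus S}N_a\to0.\tag{4.2}$$
In particular, $M$, $\mathbb M$ and $\varphi^*M$ have the same image in $H^i_I(A/p^r)$. This proves (a).

**Step 2: finiteness of $U=\mathbb M/G$.** The image of $G$ in $\mathbb M/M=\bigoplus_{a\ge1}N_a$ is $g$-divisible. By (∗) and Proposition 3.2, it is everything. So $U$ is a quotient of $M$, and is therefore $g$-power torsion.

Since $U$ is also $p$-power torsion, it is a quotient of $H^i_I(W[x][1/h])$. By Lemma 2.1, its $D$-module subquotients killed by $p$ have finite length.

For a $p$-power torsion $D$-module $V$ with this finiteness property, put
$$c(V)=\operatorname{length}V[p]-\operatorname{length}V/pV.$$
This is additive in short exact sequences. The chain $(p^rV)[p]$ stabilizes, so $V_{\rm div}:=p^rV$ is $p$-divisible for large $r$. Hence $c(V)=\operatorname{length}V_{\rm div}[p]\ge0$, with equality exactly when $V$ is killed by a power of $p$.

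**Step 3: $U$ is a unit module.** By Step 1 and (4.2), $G+\varphi^*\mathbb M=\mathbb M$. The module
$$G'=G\cap\varphi^*\mathbb M=\ker(G\to N_0)$$
is $\varphi(\Sigma)$-divisible. A basis of $A$ over $\varphi(A)$ gives coordinate maps $\psi:\varphi^*\mathbb M\to\mathbb M$, which satisfy $\psi(\varphi(a)y)=a\psi(y)$. Each $\psi(G')$ is thus a $\Sigma$-divisible submodule, and so lies in $G$. Hence $G'\subseteq\varphi^*G$. We obtain a $D$-linear surjection
$$\theta:U=\varphi^*\mathbb M/G'\longrightarrow\varphi^*\mathbb M/\varphi^*G=\varphi^*U.$$

The functor $\varphi^*$ is exact and faithful, so it cannot decrease length. Therefore $c(\varphi^*U)\ge c(U)$, and $\ker\theta$ is killed by a power of $p$. This kernel is a quotient of $\varphi^*G$, so it is $\varphi(g)$-divisible. As $p$ is nilpotent on it, it is $\Sigma$-divisible. But $U$ has no nonzero $\Sigma$-divisible submodule. Thus $\theta$ is an isomorphism.

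**Step 4: conclusion.** Choose $N$ such that $p^NU$ is $p$-divisible. It is the union of the finite unit modules $(p^NU)[p^r]$, so it is $g$-divisible by Lemma 2.4. Its preimage $\widetilde G\subseteq\mathbb M$ is $g$-divisible and contains $p^N\mathbb M$. Since $g$ is injective on $\mathbb M/M$, the module $\widetilde G\cap M$ is also $g$-divisible. This proves (b). ∎

## 5. Proof of Theorem D

**Lemma 5.1.** *Let $X$ be flat and of finite type over $W$, and let $y$ be a closed point of its special fibre. Suppose $\mathcal O_{X,y}$ is regular of dimension $n$ and $p\in\mathfrak m_y^2$. Then a neighbourhood of $y$ is isomorphic to an open subset of a hypersurface $V(g')\subseteq\mathbb A^n_W$. In any affine coordinates, $\delta(g')$ is a unit at $y$.*

*Proof.* Replace $X$ by an integral projective closure of a neighbourhood of $y$. Its special fibre $X_k$ has dimension $n-1$. Choose forms $\ell_0,\dots,\ell_n$ of the same large degree such that:

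- $\ell_0(y)\ne0$;
- $\ell_1/\ell_0,\dots,\ell_n/\ell_0$ generate the maximal ideal of $\mathcal O_{X_k,y}$;
- $y$ is the only common zero of $\ell_1,\dots,\ell_n$ on $X_k$.

General forms with prescribed first-order jets at $y$ have these properties. Lifting them to $W$ gives a finite map $X\to\mathbb P^n_W$ whose scheme-theoretic fibre through $y$ is $\operatorname{Spec}k$. By Nakayama's lemma, it is a closed immersion over a neighbourhood of the image of $y$. Its image is a hypersurface $V(g')$.

Let $\mathfrak n$ be the maximal ideal of $\mathbb A^n_W$ at $y$. The hypotheses force $g'\in pu+\mathfrak n^2$ with $u$ a unit. Evaluation at the Teichmüller lift of $y$ commutes with $\varphi$ and sends $g'$ to a uniformizer of $W$. So it sends $\delta(g')$ to a unit. ∎

*Proof of Theorem D.* By Popescu's theorem [Po], $A$ is a filtered colimit of smooth $W$-algebras. Localize them at the preimages of $\mathfrak m$, obtaining $A=\varinjlim(A_\nu,\mathfrak m_\nu)$. We may choose compatible lifts $g_\nu\in p+\mathfrak m_\nu^2$ of $g$. We also lift generators of $I$, obtaining ideals $I_\nu\ni g_\nu$. Put
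$$B_\nu=\widehat{A_\nu},\qquad M_\nu=H^i_{I_\nu}(B_\nu).$$
Čech cohomology commutes with filtered colimits and with flat base change. Hence
$$M=\varinjlim_\nu A\otimes_{B_\nu}M_\nu.\tag{5.1}$$

Apply Lemmas 5.1 and 3.1 to the ramified regular local ring $A_\nu/g_\nu$, and lift the resulting coordinates to $A_\nu$. This makes $B_\nu$ a local chart in which $(g_\nu)$ and $I_\nu$ are extended from polynomial data as in Section 3. By Proposition 4.1 and flat base change, (a) and (b) hold for $M_\nu$.

By (5.1), $M/p^rM$ is the union of the images of the unit morphisms $A\otimes M_\nu/p^rM_\nu\to H^i_I(A/p^r)$. This proves (a). In particular, $M/pM$ has finite length over $D$.

Let $G_\nu$ be the largest $g_\nu$-divisible submodule of $M_\nu$. For large $r$, the module $U_\nu=M_\nu/G_\nu$ is the quotient of the finite unit module $M_\nu/p^rM_\nu$ by its largest $g_\nu$-divisible submodule $V$. On modules killed by $p^r$, divisibility by $g_\nu$ and by $\varphi(g_\nu)$ are equivalent. So $\varphi^*V$ and $\Psi V$ are both $g_\nu$-divisible, and hence both lie in $V$. Thus $V=\varphi^*V$, and $U_\nu$ is a finite unit module.

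The transition maps preserve the $G_\nu$. The induced maps between the modules $A\otimes U_\nu$ are unit morphisms, since they come from base change maps on local cohomology modulo $p^r$. Therefore
$$U=\varinjlim_\nu A\otimes_{B_\nu}U_\nu$$
is a unit module and a union of finite unit submodules. By (5.1), it is the quotient of $M$ by a $g$-divisible $D$-submodule.

The module $U/pU$ is finitely generated over $D$, and $U$ is $p$-power torsion. So $U=U[p^N]+pU$ for some $N$, and $p^NU$ is $p$-divisible. By Lemma 2.4 it is $g$-divisible. Its preimage in $M$ proves (b). ∎

## 6. Proofs of Theorems A, B and C

Let $R$ be a regular local ring. There is a flat local map $R\to R'$ with $\mathfrak m_RR'=\mathfrak m_{R'}$, where $R'$ is complete and regular with algebraically closed residue field. This map preserves dimension and depth. Being a $\mathbb Q$-vector space descends along it. So does finiteness of the set of minimal primes of a module, by going-down.

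The equicharacteristic and unramified cases of our statements are covered by [HS, L1, L3, M2]. For the local case of Theorem A, for Theorem B, and for the first assertion of Theorem C, we may thus assume $R=A/g$, with $A$ and $g$ as in Theorem D.

Write $I$ also for its preimage in $A$, and put $M^i=H^i_I(A)$. There is an exact sequence
$$0\to M^i/gM^i\to H^i_I(R)\to M^{i+1}[g]\to0.\tag{6.1}$$
By Theorem D, the left term is killed by some $p^N$, and $M^i/p^NM^i$ is a finite unit module. By [L3], $M^{i+1}$ has finitely many associated primes and finite Bass numbers over $A$.

*Proof of Theorem A.* In the local case, the left term of (6.1) has closed support by Lemma 2.3, applied to $M^i/p^NM^i$. The right term has finitely many associated primes. So the middle term has closed support.

Now let $R$ be finitely generated over $\mathbb Z$. We may assume it is a domain, and by [HS] that it has characteristic zero. Some $R[1/m]$ is smooth over $\mathbb Z$, and there the support is closed by [BBLSZ]. A constructible set stable under specialization is closed. So it suffices to show that the support meets each $V(p)$ in a closed set.

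This can be checked after base change to $W=W(\overline{\mathbb F}_p)$, which preserves regularity, and then near each closed point of the special fibre. Near an unramified point the ring is smooth over $W$, and [BBLSZ, Theorem 4.1] applies. Near a ramified point, Lemmas 5.1 and 3.1 put us in the setting of Section 3, since $p$-adic completion does not change supports along $V(p)$. Sequence (6.1) holds in that setting too. Its left term has closed support by Proposition 4.1 and Lemma 2.3. Its right term has the same support as $M^{i+1}$, which is closed by [BBLSZ] applied to $W[x]$. ∎

*Proof of Theorem B.* Let $G$ be the largest $g$-divisible submodule of $M^{i+1}$, and put $H'=G[g]$. Choose $N$ large enough for both $M^i$ and $M^{i+1}$ in Theorem D. The composite
$$H^i_I(R)\to M^{i+1}[g]\xrightarrow{\ p^N\ }H'$$
has kernel and cokernel killed by $p^{2N}$. Since $H'\subseteq M^{i+1}$, it has finitely many associated primes.

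The argument given for $U_\nu$ in Section 5 shows that $M^{i+1}/G$ is a finite unit module. It is therefore a finite iterated extension of $F$-finite modules. These have finite Bass numbers over $A/p$, hence over $A$. It follows that $G$ has finite Bass numbers over $A$. As $G$ is $g$-divisible, $\operatorname{RHom}_A(R,G)=H'$. So for every prime $\mathfrak p\ni g$,
$$\operatorname{Ext}^a_{R_{\mathfrak p}}(\kappa(\mathfrak p),H'_{\mathfrak p})=\operatorname{Ext}^a_{A_{\mathfrak p}}(\kappa(\mathfrak p),G_{\mathfrak p}),$$
and this space is finite-dimensional. ∎

*Proof of Theorem C.* Put $c=d-t=\operatorname{pd}_RR/I$ and $\overline R=R/p$. We first show, by a derived form of the argument of Peskine and Szpiro [PS], that
$$H^i_I(\overline R)=0\qquad(i>c).\tag{6.2}$$

The simplicial $\overline R$-algebra $B=R/I\otimes^L_R\overline R$ is a perfect complex of Tor-amplitude $[-c,0]$, supported on $V(I)$. So are its derived Frobenius pullbacks $B_e$. The relative Frobenius maps $B_{e+1}\to B_e$ and the unit maps give a morphism
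$$\mathcal E=\varinjlim_e\operatorname{RHom}_{\overline R}(B_e,\overline R)\longrightarrow R\Gamma_I(\overline R).$$
Let $\kappa$ be the perfect closure of the residue field at a point of $V(I\overline R)$. Then $\pi_0(B\otimes^L\kappa)=\kappa$, and Frobenius kills the higher homotopy groups [BS1, Proposition 11.6 and Remark 11.8]. So the morphism becomes an isomorphism after $\otimes^L\kappa$. At all other points both sides have zero fibre. Over a Noetherian ring, a complex whose derived fibres all vanish is zero. Hence the morphism is an isomorphism. Since $\mathcal E$ has no cohomology above degree $c$, this proves (6.2).

Let $i>c$. Since $\dim A-\operatorname{depth}A/I=c+1$, the unramified case [M2, Theorem 3] shows that $M^{i+1}$ is a $\mathbb Q$-vector space. By (6.1) and (6.2),
$$M^i/(p,g)M^i\cong H^i_I(R)/pH^i_I(R)\subseteq H^i_I(\overline R)=0.$$
But $M^i/gM^i$ is killed by $p^N$, so it is zero. Thus $H^i_I(R)\cong M^{i+1}[g]$ is a $\mathbb Q$-vector space.

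Parts (1) and (2) now follow as in [M2], working with the original ring $R$. It suffices to prove the vanishing at each maximal ideal $\mathfrak q\supseteq I$ of $R[1/p]$. There $\dim R_{\mathfrak q}=d-1$ and $\operatorname{depth}(R/I)_{\mathfrak q}\ge t-1$. In equal characteristic zero, depth at least two gives $\operatorname{cd}\le\dim-2$ by the second vanishing theorem. For rings essentially of finite type over a field, depth at least three gives $\operatorname{cd}\le\dim-3$ by [DT, Corollary 2.8]. ∎
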